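\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Af}{\mathbb{A}_{f}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Qpb}{\overline{\QQ}_p}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
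\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Multiplicities of Hecke eigenvalues in $p$-power level]{On multiplicities of Hecke eigenvalues in $p$-power level and the decomposition of modular Jacobians over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hecke eigenvalues, multiplicities, Iwasawa algebras, modular symbols, modular Jacobians}

\begin{abstract}
Let $p$ be a prime, $N$ be an integer prime to $p$, and $q$ be a prime not dividing $Np$. We prove that every eigenvalue of $T_q$ on $S_k(Np^m,\chi)$, $k\geq2$, has multiplicity $O\big((kp^m)^{1/2}\log(kp^m)\big)$, uniformly in $k$, $m$, $\chi$ and the eigenvalue. The dimension of this space grows like $kp^m$, and the known bounds from the trace formula save only a logarithm. For a fixed nebentypus we obtain $O(kp^{m/2})$, which is best possible in $m$. The proof combines the methods of Harris, Calegari--Emerton and Marshall with two further ingredients: a version of Harris's estimate which is uniform in algebraic families of Iwasawa modules, and an interpolation lemma for torus invariants in characteristic $p$. As an application, we bound the isotypic components of $J_0(Np^m)$ over $\FF_q$.
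\end{abstract}
\maketitle

\section{Introduction}

How many eigenforms of a given weight and level can have the same Hecke eigenvalue at one prime $q$? In weight two, this asks how often one abelian variety can occur in the reduction modulo $q$ of a modular Jacobian. For the eigenvalue $0$, it is a vertical version of Lehmer's question.

Serre \cite{Se} proved that the normalized eigenvalues of $T_q$ on $S_k(\Gamma_0(M))$ become equidistributed for a measure without atoms. Hence every multiplicity is $o(\dim S_k(\Gamma_0(M)))$. Murty and Sinha \cite{MS} made this quantitative and obtained the bound
\begin{equation}\label{logbound}
O\left(\dim S_k(\Gamma_0(M))\cdot\frac{\log q}{\log kM}\right).
\end{equation}
Sarnak--Zubrilina \cite{SZ} gave finer estimates for the convergence to the limiting measure, and Kumar--Mondal--Ross--Xue \cite{KMRX} recently proved the analogue of \eqref{logbound} on Atkin--Lehner subspaces. As explained in \cite[\S1.1]{CS}, a logarithmic saving is what the trace formula typically gives for a local condition of Plancherel measure zero, and the problem is to do better.

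Two results in the weight aspect go further by $p$-adic methods. Calegari and Talebizadeh Sardari \cite{CS} showed that, for odd $q$ and a fixed level prime to $q$, only finitely many non-CM eigenforms of even weight have $a_q=0$. Fu \cite{Fu}, improving on Marshall \cite{Ma} and Hu \cite{Hu}, obtained sharp bounds for the multiplicities of algebraic representations in a fixed torsion Iwasawa module. The first result is specific to the eigenvalue $0$, and the constant in the second depends on the module.

In this article we treat the levels $Np^m$ with $N$ and $p$ fixed. We replace the logarithmic saving in \eqref{logbound} by a square root saving, for all eigenvalues and all nebentypus characters at once, and we show that the exponent of the level is the true one.

\subsection{The main result}

We fix a prime $p$ (we allow $p=2$), an integer $N\geq1$ prime to $p$, distinct primes $q_1,\dots,q_r$ not dividing $Np$, and an integer $D\geq1$. For $k\geq2$, $m\geq0$, a Dirichlet character $\chi$ modulo $Np^m$, and $Q\in\CC[X_1,\dots,X_r]$, put
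\[
\mathbf{m}(Q;k,m,\chi)\coloneqq\dim_{\CC}\ker\big(Q(T_{q_1},\dots,T_{q_r})\mid S_k(Np^m,\chi)\big).
\]
For $r=1$ and $Q=X-\lambda$, this is the multiplicity of the eigenvalue $\lambda$.

\begin{thmx}[Theorems \ref{main1} and \ref{main2}, Proposition \ref{sharp}]\label{thmA}
Let $Q$ be any non-zero polynomial of degree at most $D$.
\begin{enumerate}
\item There is a constant $C$, depending only on $N,p,q_1,\dots,q_r,D$, such that for all $k\geq2$, $m\geq0$ and $\chi$,
\[
\mathbf{m}(Q;k,m,\chi)\leq C\,(kp^m)^{1/2}\log(kp^m).
\]
\item If the conductor of $\chi$ divides $Np^c$, then $\mathbf{m}(Q;k,m,\chi)\leq C'kp^{m/2}$, where $C'$ depends only on the same data and on $c$.
\item For all primes $p\neq q$ and all $k\geq2$, there are $N$ prime to $pq$ and $\chi$ modulo $N$ such that the eigenvalue $0$ of $T_q$ on $S_k(Np^m,\chi)$ has multiplicity $\gg p^{m/2}$.
\end{enumerate}
\end{thmx}

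\begin{rem}
The coefficients of $Q$ may depend arbitrarily on $k$, $m$ and $\chi$. Thus the theorem applies to every eigenvalue of $T_n$, for a fixed $n>1$ prime to $Np$. It also bounds the number of eigenforms whose Hecke polynomial $X^2-a_qX+\chi(q)q^{k-1}$ has a double root.
\end{rem}

\begin{rem}
Our constants depend on $N$ and $p$, so the theorem says nothing about, for instance, growing prime levels. We do not claim that the exponent of $k$ is optimal.
\end{rem}

\subsection{Outline of the proof}\label{outline}

Let $K=\SL(\Zp)$, and let $K_n$ be its principal congruence subgroup of level $p^n$. To a polynomial relation between Hecke operators we attach a smooth representation $\pi$ of $\SL(\Qp)$ in characteristic $p$. It is the reduction of the kernel of that relation on a space of completed modular symbols.

The first step is the estimate
\begin{equation}\label{step1}
\dim\pi^{K_n}\leq Cp^{2n}.
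\end{equation}
For one fixed relation, this follows from the method of Calegari--Emerton \cite{CE}: the trace formula shows that a certain Iwasawa module is torsion, and an estimate of Harris \cite{Ha} then saves a factor $p^n$. However, our eigenvalues range over the non-compact ring $\overline{\ZZ}_p$, and we need a single constant $C$. We obtain it by showing that all the modules involved have generators killed by elements of one finite-dimensional space (Proposition \ref{uniform}).

The estimate \eqref{step1} suffices for part (2) of Theorem \ref{thmA}. When $\chi$ has conductor divisible by $p^m$, the same argument gives only the trivial bound. For the general case we follow Marshall \cite{Ma} and pass to the invariants of $TK_n$, where $T$ is the group of diagonal matrices in $K_1$. The second step is the following inequality.

\begin{thmx}[Theorem \ref{torus}]\label{thmB}
For every smooth representation $\pi$ of $K$ over a field of characteristic $p$, and every $n\geq1$,
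\[
\dim\pi^{TK_n}\leq2p^5\sum_{i=1}^{n}i\,p^{-i}\dim\pi^{K_i}.
\]
In particular, \eqref{step1} implies $\dim\pi^{TK_n}\leq4p^5C\,np^n$.
\end{thmx}

Under the hypothesis \eqref{step1}, Marshall \cite{Ma} proved a bound of the shape $p^{(4/3+o(1))n}$, where $o(1)\to0$ as $p\to\infty$. Hu \cite{Hu} obtained the order of growth $np^n$ for admissible representations of $\mathrm{GL}_2(\Qp)$ with a central character, using results of Morra and Pa\v{s}k\={u}nas, with a constant depending on the representation. Theorem \ref{thmB} requires only an action of $K$, and its dependence on $C$ is explicit, which is what we need.

Its proof is elementary. A linear relation between unipotent translates of $T$-fixed vectors can be twisted by $T$. This produces a polynomial vanishing at all the points $(1+X)^{1+p^3i}$, and we recover its leading coefficient by interpolating these twists. The argument is a quantitative form of the Dedekind--Artin independence argument, and the count of denominators is a characteristic $p$ counterpart of the one in Amice's theory of interpolation \cite{Am}.

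\subsection{Jacobians of modular curves over finite fields}

Fix a prime $q\nmid Np$. The dimension of $J_0(Np^m)$ grows like $p^m$.

\begin{thmx}[Theorem \ref{jac}]\label{thmC}
There are constants $C,c>0$, depending only on $N,p,q$, such that the following hold for all $m\geq1$.
\begin{enumerate}
\item Every simple abelian variety over $\FF_q$ occurs at most $Cp^{m/2}$ times in $J_0(Np^m)_{\FF_q}$, up to isogeny.
\item The simple factors of $J_0(Np^m)_{\FF_q}$ of dimension at most $c\sqrt m$ have total dimension at most $Cp^{3m/4}$.
\item Let $B$ be an abelian variety over $\FF_q$. At most $Cm\dim B$ isogeny classes of $\QQ$-simple factors of $J_0(Np^m)$ have a reduction modulo $q$ which shares a simple factor with $B$.
\end{enumerate}
\end{thmx}

The threshold in (2) has the size of $(\log M)^{1/2}$, where $M=Np^m$. The same deduction from \eqref{logbound} reaches $(\log\log M)^{1/2}$.

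\subsection{Plan of the article}

Section \ref{symb} introduces completed modular symbols and relates them to classical forms. Section \ref{prelim} contains the input from the trace formula. We prove \eqref{step1} in Section \ref{iwa} and Theorem \ref{thmB} in Section \ref{interp}. Theorem \ref{thmA} is proved in Section \ref{mult}, and Theorem \ref{thmC} in Section \ref{jacsec}.

\section{Completed modular symbols}\label{symb}

\subsection{Setup and notations}

Fix an isomorphism $\Qpb\cong\CC$. The letter $E$ denotes a finite extension of $\Qp$, with ring of integers $\OO$, uniformizer $\varpi$ and residue field $\FF$. We enlarge $E$ whenever necessary.

Put $G=\SL(\Qp)$, $K=\SL(\Zp)$ and $K_n=\ker(K\to\SL(\ZZ/p^n))$. Write
\[
u(x)=\sm1x01,\qquad\bar u(x)=\sm10x1,\qquad T=\{\diag(t,t^{-1}):t\in1+p\Zp\}.
\]
For integers $b,c$ with $b+c\geq1$, define the pro-$p$ group
\[
J(b,c)\coloneqq\left\{\sm\alpha\beta\gamma\delta\in G:\alpha,\delta\in1+p\Zp,\ \beta\in p^b\Zp,\ \gamma\in p^c\Zp\right\}.
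\]
The identity $\sm\alpha\beta\gamma\delta=\bar u(\gamma/\alpha)\diag(\alpha,\alpha^{-1})u(\beta/\alpha)$ gives
\begin{equation}\label{iwahori}
J(b,c)=\bar u(p^c\Zp)\,T\,u(p^b\Zp).
\end{equation}
In particular $J(n,n)=TK_n$ for $n\geq1$. Conjugation by $\diag(p,p^{-1})$ takes $J(b,c)$ to $J(b+2,c-2)$.

For $k\geq2$, let $V_k$ be the space of polynomials in $z$ over $E$ of degree at most $k-2$, with the action of $G$ given by
\begin{equation}\label{action}
\left(\sm\alpha\beta\gamma\delta F\right)(z)=(\alpha+\gamma z)^{k-2}F\left(\frac{\beta+\delta z}{\alpha+\gamma z}\right).
\end{equation}

\subsection{The representation $\Pi$ and its dual}

Let $\Delta_0$ be the group of divisors of degree zero on $\mathbb{P}^1(\QQ)$. Let $U^p$ be the subgroup of $\prod_{\ell\neq p}\SL(\ZZ_\ell)$ of elements congruent to $\sm1*01$ modulo $N$.

\begin{defi}
Let $\Pi_\OO$ be the $\OO$-module of functions $\phi:\Delta_0\times\SL(\Af)/U^p\to\OO$ which are additive in the first variable, continuous in the second, and satisfy $\phi(\gamma\partial,\gamma g)=\phi(\partial,g)$ for all $\gamma\in\SL(\QQ)$.
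\end{defi}

This is the modular symbol description of Emerton's completed cohomology with compact support \cite{Em}. The group $G$ acts on it by right translation. For a prime $q\nmid Np$, put
\[
(H_q\phi)(\partial,g)=(q+1)\phi(\partial,g)+\sum_x\phi(\partial,gx),
\]
where $x$ runs over $\SL(\ZZ_q)\diag(q,q^{-1})\SL(\ZZ_q)/\SL(\ZZ_q)$. The operators $H_q$ commute with each other and with $G$.

By strong approximation,
\begin{equation}\label{strong}
\SL(\Af)=\SL(\QQ)\,J\,U^p\qquad\text{for every open subgroup }J\subset K.
\end{equation}
Hence restriction to $\Delta_0\times K$ identifies $\Pi_\OO$ with $\Hom_{\Gamma_1(N)}(\Delta_0,C(K,\OO))$. By Manin \cite{Man}, $\Delta_0$ is finitely generated over $\ZZ[\Gamma_1(N)]$. Evaluation on generators therefore identifies $\Pi_\OO$ with a closed $K$-stable submodule of a finite direct sum of copies of $C(K,\OO)$, cut out by linear equations. It follows that $\Pi_\OO=\Pi_{\Zp}\otimes\OO$ and that $\Pi_\OO/\varpi$ is a smooth representation of $G$.

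By the duality of \cite[Theorems 1.2 and 3.5]{ST}, the module $\mathcal{M}\coloneqq\Hom_{\Zp}(\Pi_{\Zp},\Zp)$ is finitely generated over $\Zp[[K]]$, and
\begin{equation}\label{dual}
\Pi_\OO=\Hom_{\Zp,\mathrm{cts}}(\mathcal{M},\OO).
\end{equation}
The $H_q$ act on $\mathcal{M}$ by $\Zp[[K]]$-linear endomorphisms.

\begin{defi}
For a non-zero $P\in E[Y_1,\dots,Y_r]$, write $P(H)=P(H_{q_1},\dots,H_{q_r})$, and put
\[
\Pi_P\coloneqq\{\phi\in\Pi_\OO:P(H)\phi=0\text{ in }\Pi_\OO[1/p]\},\qquad\pi_P\coloneqq\Pi_P/\varpi\Pi_P.
\]
\end{defi}

Since $\Pi_P$ is $G$-stable and saturated in $\Pi_\OO$, the space $\pi_P$ is a smooth representation of $G$ over $\FF$.

\subsection{Relation to classical forms}

Let $J\subset K$ be open, and put $\Gamma_J=\Gamma_1(N)\cap J$. The map $\Phi\mapsto\Phi(-,1)$ is an isomorphism
\begin{equation}\label{control}
(V_k\otimes_\OO\Pi_\OO)^J\cong\Hom_{\Gamma_J}(\Delta_0,V_k).
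\end{equation}
Indeed, by \eqref{strong}, its inverse sends $\psi$ to the function $(\partial,\gamma hv)\mapsto h^{-1}\psi(\gamma^{-1}\partial)$, where $\gamma\in\SL(\QQ)$, $h\in J$ and $v\in U^p$. This function is bounded because $\Delta_0$ is finitely generated over $\ZZ[\Gamma_J]$.

Under \eqref{control}, the operator $H_q$ becomes
\begin{equation}\label{heckeclass}
(H_q\psi)(\partial)=(q+1)\psi(\partial)+\sum_\xi\xi\,\psi(\xi^{-1}\partial).
\end{equation}
Here $\xi$ runs, modulo $\Gamma_J$ on the right, over the elements of $\SL(\ZZ[1/q])\cap J$ which are congruent to $\sm1*01$ modulo $N$ and for which $q\xi$ is a primitive integral matrix.

Let $I(m)\subset K$ be the group of matrices congruent to $\sm1*01$ modulo $p^m$, so that $\Gamma_{I(m)}=\Gamma_1(Np^m)$.

\begin{lem}\label{classical}
There is an injection $f\mapsto\Phi_f$ of $S_k(\Gamma_1(Np^m))$ into $(V_k\otimes\Pi_\OO)^{I(m)}\otimes_E\CC$ with the following properties for $f\in S_k(Np^m,\chi)$.
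\begin{enumerate}
\item $H_q\Phi_f=\Phi_{f'}$, where $f'=\chi(q)^{-1}q^{2-k}T_q^2f$.
\item If $m\geq1$, then $J(0,m)$ acts on $\Phi_f$ through a character $\nu_\chi$ of $p$-power order which depends only on $\chi$.
\end{enumerate}
\end{lem}

\begin{proof}
Compose the Eichler--Shimura period map, which is injective, with the inverse of \eqref{control}. The period map is compatible with the action of $\SL(\QQ)$, so \eqref{heckeclass} corresponds to $f\mapsto(q+1)f+\sum_\xi f|_k\xi^{-1}$.

Choose $\sigma\in\SL(\ZZ)$ congruent to $\diag(q^{-1},q)$ modulo $Np^m$. The matrices $q\sigma\xi^{-1}$ are coset representatives for the Hecke operator $T(1,q^2)$ of $\Gamma_1(Np^m)$. Hence
\[
T(1,q^2)f=\chi(q)q^{k-2}\sum_\xi f|_k\xi^{-1}.
\]
Now (1) follows from the relation $T_q^2=T(1,q^2)+(q+1)\chi(q)q^{k-2}$.

For (2), the subgroup $I(m)$ is normal in $J(0,m)$, and the quotient is a $p$-group. Its elements are represented by elements of $\Gamma_1(N)\cap J(0,m)$, and these act on the right side of \eqref{control} as diamond operators.
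\end{proof}

For even $n\geq2$, conjugation by $\diag(p^{-n/2},p^{n/2})\in G$ takes $K_n$ to a subgroup $K_n'$ with $I(2n)\subset K_n'\subset K$. The associated congruence subgroup is $\Gamma_n'=\Gamma_1(Np^n)\cap\Gamma_0(p^{2n})$, and
\begin{equation}\label{decomp}
S_k(\Gamma_n')=\bigoplus_{\chi\bmod Np^n}S_k(Np^{2n},\chi).
\end{equation}
For $f$ in this space, $\Phi_f$ is fixed by $K_n'$.

We will pass to characteristic $p$ by means of the following observation.

\begin{lem}\label{reduce}
Let $L$ be a finite free $\OO$-module with an action of a subgroup $J\subset K$. Then
\[
\dim_E\big(L[1/p]\otimes_\OO\Pi_P\big)^J\leq\dim_\FF\big(L/\varpi\otimes_\FF\pi_P\big)^J.
\]
\end{lem}

\begin{proof}
The module $L\otimes\Pi_P$ is torsion-free and $\varpi$-adically separated. A finite-dimensional subspace of the left side therefore meets it in a saturated lattice of that subspace. The reduction of this lattice injects into the right side.
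\end{proof}

\section{Preliminaries related to the distribution of Hecke eigenvalues}\label{prelim}

We recall the estimate that Serre deduced from the Eichler--Selberg trace formula. Put $\psi(M)=[\SL(\ZZ):\Gamma_0(M)]$, and let $d(M)$ be the number of divisors of $M$.

\begin{thm}[{\cite[\S4]{Se}}]\label{serre}
Let $\chi$ be a character modulo $M$ with $\chi(-1)=1$, and let $l$ be prime to $M$. Then
\[
\Tr\big(T_l\mid S_2(M,\chi)\big)=\frac{\psi(M)}{12}\chi(\sqrt l)+O_l\big(M^{1/2}d(M)\big),
\]
uniformly in $\chi$, where $\chi(\sqrt l)=0$ if $l$ is not a square.
\end{thm}

\begin{prop}\label{littleo}
For every non-zero $P$, we have $\dim_E\Pi_P[1/p]^{K_n}=o(p^{3n})$ as $n\to\infty$ through even integers.
\end{prop}

\begin{proof}
We may replace $K_n$ by its conjugate $K_n'$. By \eqref{control} with $k=2$, we must bound the kernel of $P(H)$ on $\Hom_{\Gamma_n'}(\Delta_0,\CC)$. This space is the compactly supported $H^1$ of the open modular curve \cite[Proposition 4.2]{AS}. It contains $S_2(\Gamma_n')\oplus\overline{S_2(\Gamma_n')}$ as a Hecke-stable subspace, whose codimension is at most the number of cusps. The number of cusps is $O(p^{2n})$, since $\Gamma_n'$ is conjugate to $\Gamma_1(N)\cap\Gamma(p^n)$. The $H_q$ are simultaneously diagonalizable on $S_2(\Gamma_n')$ with real eigenvalues, so the two summands contribute equally. Since $\dim S_2(\Gamma_n')=O(p^{3n})$, it suffices to show that the proportion of eigenforms in \eqref{decomp} killed by $P(H)$ tends to zero.

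For each even $\chi$ choose square roots of the $\chi(q_i)$. For an eigenform with nebentypus $\chi$, put $x_i=a_{q_i}/(\chi(q_i)q_i)^{1/2}\in[-2,2]$. By Lemma \ref{classical}, $H_{q_i}$ acts on it by $q_ix_i^2$.

Let $U_e$ be the polynomial with $U_e(2\cos\theta)=\sin((e+1)\theta)/\sin\theta$. Apply Theorem \ref{serre} with $l=\prod q_i^{e_i}$ and with $l=1$. It shows that the mean of $\prod_iU_{e_i}(x_i)$ over an eigenbasis of \eqref{decomp} tends to $\prod_iq_i^{-e_i/2}$ if all $e_i$ are even, and to $0$ otherwise. These are the corresponding integrals for the product of the Plancherel measures
\[
\frac{q_i+1}{\pi}\cdot\frac{(1-x^2/4)^{1/2}}{(q_i^{1/2}+q_i^{-1/2})^2-x^2}\,dx
\]
(see \cite[\S2]{Se}). So the points $(x_1,\dots,x_r)$ become equidistributed for an absolutely continuous measure on $[-2,2]^r$. The set where $P(q_1x_1^2,\dots,q_rx_r^2)=0$ is closed and has measure zero, and the claim follows.
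\end{proof}

\section{Families of torsion Iwasawa modules}\label{iwa}

\subsection{The estimate of Harris}

The group $K_2$ is a uniform pro-$p$ group of dimension $3$. Put $\Lambda=\Zp[[K_2]]$, $\Lambda_\OO=\Lambda\otimes_{\Zp}\OO$ and $\Lambda_E=\Lambda\otimes_{\Zp}E$. These rings are left and right Noetherian domains.

Let $\mathfrak m$ be the augmentation ideal of $\FF[[K_2]]$. The associated graded ring is $\FF[X_1,X_2,X_3]$, where $X_i$ is the symbol of $g_i-1$ for a minimal set of topological generators $g_1,g_2,g_3$; see \cite[Chapter 7]{DDMS}. For a non-zero $d\in\FF[[K_2]]$, let $\ord(d)$ be the largest $e$ with $d\in\mathfrak m^e$.

The next lemma is the basic case of the estimate in \cite{Ha}. We include the proof because we need the constant.

\begin{lem}\label{harris}
For $0\neq d\in\FF[[K_2]]$ and $n\geq2$,
\[
\dim_\FF\FF[K_2/K_n]/\FF[K_2/K_n]d\leq\ord(d)\,p^{2n-4}.
\]
\end{lem}

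\begin{proof}
Put $s=p^{n-2}$. Then $(g_i-1)^s=g_i^s-1$ vanishes in $\FF[K_2/K_n]$. So the graded module of the quotient in question is a quotient of $\FF[X_1,X_2,X_3]/(X_1^s,X_2^s,X_3^s,\sigma)$, where $\sigma$ is the symbol of $d$. Let $X_1^{a_1}X_2^{a_2}X_3^{a_3}$ be the leading monomial of $\sigma$ for some monomial order. The last ring is spanned by the monomials which have all exponents less than $s$ and are not divisible by this one. There are at most $(a_1+a_2+a_3)s^2$ of them.
\end{proof}

We use two standard consequences of the Ore conditions in a left and right Noetherian domain $R$. A finitely generated left $R$-module which is not torsion admits a non-zero homomorphism to $R$. Finitely many elements of a torsion module are killed by a common non-zero element of $R$.

\begin{lem}\label{torsion}
Let $M$ be a finitely generated $\Lambda_E$-module such that $\dim_EM_{K_n}=o(p^{3n})$ along some sequence $n\to\infty$. Then $\Hom_{\Lambda_E}(M,\Lambda_E)=0$.
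\end{lem}

\begin{proof}
The image of a non-zero homomorphism contains some $d\in\Lambda_\OO\smallsetminus\varpi\Lambda_\OO$. Then the image of $M_{K_n}$ in $E[K_2/K_n]$ contains $E[K_2/K_n]d$. By Lemma \ref{harris}, this left ideal has dimension $p^{3n-6}-O(p^{2n})$, a contradiction.
\end{proof}

\subsection{Uniformity in families}

Let $M$ be a finitely generated $\Lambda$-module, and let $h_1,\dots,h_s\in\End_\Lambda(M)$. For $z\in E^s\smallsetminus\{0\}$, put
\[
M_z=(M\otimes E)\big/\big(\textstyle\sum_iz_ih_i\big)(M\otimes E),
\]
and let $M_z^\circ$ be the image of $M\otimes\OO$ in $M_z$. Both constructions commute with enlarging $E$. The dimensions below therefore make sense for every non-zero $z\in\Qpb^{\,s}$.

\begin{prop}\label{uniform}
Suppose that for every non-zero $z\in\Qpb^{\,s}$ we have $\dim_E(M_z)_{K_n}=o(p^{3n})$ along some sequence $n\to\infty$. Then there is a constant $C$ such that
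\[
\dim_\FF(M_z^\circ/\varpi)_{K_n}\leq Cp^{2n-4}
\]
for all non-zero $z\in\Qpb^{\,s}$ and all $n\geq2$.
\end{prop}

\begin{proof}
Let $e_1,\dots,e_a$ generate $M$.

\emph{Step 1. There is a finite-dimensional subspace $V\subset\Lambda\otimes\Qpb$ such that, for every $z\neq0$, some non-zero element of $V$ kills the images of $e_1,\dots,e_a$ in $M_z\otimes_E\Qpb$.}

By Noetherian induction, it suffices to find such a space for the points $z$ in a dense open subset of a given irreducible locally closed subvariety $Z\subset\mathbb{A}^s\smallsetminus\{0\}$ over $\Qpb$. We may assume that $Z$ is affine and defined over $E$. Let $A$ be its coordinate ring over $E$, and put $R=\Lambda_E\otimes_EA$. As a quotient of a polynomial ring over $\Lambda_E$, the ring $R$ is left and right Noetherian.

Write a non-zero $x\in R$ as $\sum_id_i\otimes\varphi_i$, with the $d_i$ linearly independent over $E$. They remain independent over $\Qpb$. So the specialization $x(z)=\sum_i\varphi_i(z)d_i$ vanishes only where all the $\varphi_i$ do, and it is non-zero on a dense open subset of $Z$. Since $Z$ is irreducible and $\Lambda\otimes\Qpb$ is a domain, it follows that $R$ is a domain.

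Let $M_Z$ be the cokernel of $\sum_iz_ih_i$ on $M\otimes_{\Zp}A$, where the $z_i\in A$ are now the coordinate functions. It is a finitely generated $R$-module whose specializations are the $M_z$. A non-zero homomorphism $M_Z\to R$ would have a non-zero specialization, by the previous paragraph. This is excluded by Lemma \ref{torsion}. Hence $M_Z$ is torsion, and some non-zero $d=\sum_id_i\otimes\varphi_i\in R$ kills the images of all the $e_j$. For $z$ in a dense open subset of $Z$, the element $d(z)$ is non-zero, lies in the span of the $d_i$, and kills the images of the $e_j$ in $M_z$. This completes Step 1.

\emph{Step 2.} Enlarging $V$, we may assume that $V=V_0\otimes\Qpb$ for a finite-dimensional $\Qp$-subspace $V_0\subset\Lambda[1/p]$. Then $L=V_0\cap\Lambda$ is a lattice in $V_0$, and $\Lambda/L$ is $p$-torsion-free. So $L/p$ is a finite-dimensional subspace of $\FF_p[[K_2]]$. Since $\bigcap_i\mathfrak m^i=0$, there is an integer $e$ such that
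\[
L/p\longrightarrow\FF_p[[K_2]]/\mathfrak m^{e+1}
\]
is injective. This map stays injective after every extension of $\FF_p$.

Given $z$, choose $E$ and a non-zero $d\in V_0\otimes E$ as in Step 1. Scale $d$ so that it lies in $L\otimes\OO$ but not in $\varpi(L\otimes\OO)$. Its reduction $\bar d$ is then non-zero, and $\ord(\bar d)\leq e$. Since $M_z^\circ\subset M_z$, the module $M_z^\circ$ is a quotient of $(\Lambda_\OO/\Lambda_\OO d)^a$. Lemma \ref{harris} now gives the result with $C=ae$.
\end{proof}

\begin{cor}\label{principal}
For every $D'\geq1$ there is a constant $C_0$, depending only on $N,p,q_1,\dots,q_r,D'$, such that
\[
\dim_\FF\pi_P^{K_n}\leq C_0\,p^{2n}
\]
for all $n\geq1$ and all non-zero $P\in\Qpb[Y_1,\dots,Y_r]$ of degree at most $D'$.
\end{cor}

\begin{proof}
Take $M=\mathcal M$, let the $h_i$ be the monomials of degree at most $D'$ in $H_{q_1},\dots,H_{q_r}$, and let $z$ be the vector of coefficients of $P$. By \eqref{dual}, we have $\Pi_P=\Hom_{\OO,\mathrm{cts}}(M_z^\circ,\OO)$. Hence $\Pi_P[1/p]^{K_n}$ is dual to $(M_z)_{K_n}$, and the hypothesis of Proposition \ref{uniform} is Proposition \ref{littleo}. Moreover, $\pi_P^{K_n}$ injects into the dual of $(M_z^\circ/\varpi)_{K_n}$. This proves the bound for $n\geq2$, and the case $n=1$ follows from $\pi_P^{K_1}\subset\pi_P^{K_2}$.
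\end{proof}

\section{Interpolation in characteristic $p$ and torus invariants}\label{interp}

In this section, $\FF$ is any field of characteristic $p$.

\subsection{The interpolation lemma}

Let $v_X$ be the $X$-adic valuation on $\FF[[X]]$. For $i\geq0$, put
\[
y_i=(1+X)^{1+p^3i}\in\FF[[X]].
\]

\begin{lem}\label{lagrange}
Let $W$ be an $\FF[[X]]$-module, let $0\leq b<p^e$, and let $w_0,\dots,w_b\in W$. Suppose that $\sum_{a=0}^by_i^aw_a=0$ for $0\leq i\leq b$. Then $X^{ep^{e+3}}w_b=0$.
\end{lem}

\begin{proof}
For $i\neq j$, the difference $y_i-y_j$ is a unit multiple of $(1+X)^{p^3(i-j)}-1$. So $v_X(y_i-y_j)=p^{3+v_p(i-j)}$. Put $\delta_i=\prod_{0\leq j\leq b,\ j\neq i}(y_i-y_j)$. For $0\leq l<e$, at most $p^{e-l}$ integers $j\in[0,p^e)$ satisfy $v_p(i-j)=l$. Therefore
\[
v_X(\delta_i)\leq\sum_{l=0}^{e-1}p^{e-l}\cdot p^{3+l}=ep^{e+3},
\]
and $c_i=X^{ep^{e+3}}/\delta_i$ belongs to $\FF[[X]]$.

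By Lagrange interpolation in $\FF((X))$, the sum $\sum_{i=0}^by_i^a/\delta_i$ equals $0$ for $a<b$ and $1$ for $a=b$. Multiplying the $i$-th relation by $c_i$ and adding gives $X^{ep^{e+3}}w_b=0$.
\end{proof}

\begin{lem}\label{key}
Let $\pi$ be a smooth representation of $K$ over $\FF$, and let $n\geq1$. Let $W\subset\pi^{TK_n}$ be a subspace containing no non-zero vector fixed by $u(p^{n-1})$. Then
\[
\dim W\leq n\,p^{5-n}\dim\pi^{K_n}.
\]
The same holds with $\bar u$ in place of $u$.
\end{lem}

\begin{proof}
If $np^4>p^n$ there is nothing to prove. Otherwise, let $e\geq0$ be the largest integer with $np^{e+4}\leq p^n$. Then $e\leq n$, so
\[
ep^{e+3}\leq p^{n-1}\qquad\text{and}\qquad p^e>p^{n-5}/n.
\]
It suffices to prove that the map
\[
W^{\oplus p^e}\longrightarrow\pi^{K_n},\qquad(w_a)_{0\leq a<p^e}\longmapsto\sum_au(a)w_a,
\]
is injective.

Let $\FF[[X]]$ act on $\pi^{K_n}$ with $1+X$ acting as $u(1)$. This is possible because $(u(1)-1)^{p^n}=u(p^n)-1$ acts as zero. Suppose that $\sum_{a=0}^bu(a)w_a=0$, with $b<p^e$ and $w_b\neq0$.

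For each $i\geq0$ there is $t\in1+p\Zp$ with $t^2=1+p^3i$, including when $p=2$. The element $\diag(t,t^{-1})$ fixes each $w_a$ and conjugates $u(a)$ to $u(t^2a)$. Applying it to the relation gives $\sum_{a=0}^by_i^aw_a=0$. By Lemma \ref{lagrange}, the vector $w_b$ is killed by $X^{p^{n-1}}$, which acts as $u(p^{n-1})-1$. This contradicts the hypothesis on $W$.

The statement for $\bar u$ follows on conjugating by $\sm0{-1}10$, which normalizes $T$ and $K_n$.
\end{proof}

\subsection{Bounds for torus invariants}

\begin{thm}\label{torus}
Let $\pi$ be a smooth representation of $K$ over $\FF$. For every $n\geq1$,
\[
\dim\pi^{TK_n}\leq2p^5\sum_{i=1}^ni\,p^{-i}\dim\pi^{K_i}.
\]
\end{thm}

\begin{proof}
The case $n=1$ is clear. For $n\geq2$, consider
\[
\pi^{J(n-1,n-1)}\subset\pi^{J(n-1,n)}\subset\pi^{J(n,n)}=\pi^{TK_n}.
\]
By \eqref{iwahori}, the group $J(n-1,n)$ is generated by $J(n,n)$ and $u(p^{n-1})$. So any complement of $\pi^{J(n-1,n)}$ in $\pi^{J(n,n)}$ satisfies the hypothesis of Lemma \ref{key}. Similarly, $J(n-1,n-1)$ is generated by $J(n-1,n)$ and $\bar u(p^{n-1})$, and the lemma applies to any complement of $\pi^{J(n-1,n-1)}$ in $\pi^{J(n-1,n)}$. Hence
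\[
\dim\pi^{TK_n}\leq\dim\pi^{TK_{n-1}}+2np^{5-n}\dim\pi^{K_n},
\]
and we conclude by induction.
\end{proof}

\begin{cor}\label{Jbc}
Let $\pi$ be a smooth representation of $G$ over $\FF$ with $\dim\pi^{K_n}\leq Cp^{2n}$ for all $n\geq1$. Then, whenever $b+c\geq1$,
\[
\dim\pi^{J(b,c)}\leq6p^6C\,(b+c)\,p^{(b+c)/2}.
\]
\end{cor}

\begin{proof}
After conjugating by a power of $\diag(p,p^{-1})$, we may assume that $|b-c|\leq2$. Put $n=\max(b,c)$. Then $1\leq n\leq(b+c)/2+1\leq\frac32(b+c)$, and $J(b,c)\supset TK_n$. By Theorem \ref{torus},
\[
\dim\pi^{J(b,c)}\leq2p^5C\sum_{i=1}^nip^i\leq4p^5C\,np^n,
\]
which gives the claim.
\end{proof}

\section{Multiplicities of Hecke eigenvalues}\label{mult}

Let $Q\in\CC[X_1,\dots,X_r]$ be non-zero of degree at most $D$, and let $k$ and $\chi$ be given. Choose $c_i\in\CC$ with $c_i^2=\chi(q_i)q_i^{k-2}$, and define $P$ by
\[
P(Z_1^2,\dots,Z_r^2)=\prod_{\epsilon\in\{\pm1\}^r}Q(\epsilon_1c_1Z_1,\dots,\epsilon_rc_rZ_r).
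\]
Then $P$ is non-zero, of degree at most $D'=2^{r-1}D$. By Lemma \ref{classical}(1), if $f\in S_k(Np^m,\chi)$ is killed by $Q(T_{q_1},\dots,T_{q_r})$, then $P(H)\Phi_f=0$.

The polynomial $P$ varies with $Q$, $k$ and $\chi$, but the constant $C_0$ of Corollary \ref{principal} does not. We take $E$ to contain the coefficients of $P$ and the values of $\chi$.

\subsection{Arbitrary nebentypus}

\begin{thm}\label{main1}
There is a constant $C$, depending only on $N,p,q_1,\dots,q_r,D$, such that
\[
\mathbf m(Q;k,m,\chi)\leq C\,(kp^m)^{1/2}\log(kp^m).
\]
\end{thm}

\begin{proof}
Since $S_k(N,\chi)\subset S_k(Np,\chi)$, we may assume that $m\geq1$. Put $J=J(0,m)$. By Lemma \ref{classical},
\begin{equation}\label{eq1}
\mathbf m(Q;k,m,\chi)\leq\dim_E\big(V_k\otimes\nu_\chi^{-1}\otimes\Pi_P\big)^J.
\end{equation}

We now use the lattice introduced for this purpose by Marshall \cite{Ma}. Let $L\subset V_k$ consist of the polynomials which map $\Zp$ into $\OO$. It has the basis $\binom zi$, $0\leq i\leq k-2$. For $\sm\alpha\beta\gamma\delta\in J$ and $z\in\Zp$, we have $\alpha+\gamma z\in1+p\Zp$. So, by \eqref{action}, $L$ is stable under $J$, and the factor $(\alpha+\gamma z)^{k-2}$ is congruent to $1$ modulo $p$. The character $\nu_\chi$ has $p$-power order, so it is trivial modulo $\varpi$.

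Let $j$ be the least integer with $p^j\geq k$. For $i<p^j$, the residue of $\binom zi$ modulo $p$ depends only on $z$ modulo $p^j$. Hence $(L\otimes\nu_\chi^{-1})/\varpi$ embeds $J$-equivariantly in the space of functions $\ZZ/p^j\to\FF$, where $J$ acts through the substitutions $z\mapsto(\beta+\delta z)/(\alpha+\gamma z)$. This action on $\ZZ/p^j$ is transitive, and the stabilizer of $0$ is $J(j,m)$. The space of functions is therefore $\mathrm{Ind}_{J(j,m)}^J\FF$.

By \eqref{eq1}, Lemma \ref{reduce} and Frobenius reciprocity,
\[
\mathbf m(Q;k,m,\chi)\leq\dim_\FF\big((\mathrm{Ind}_{J(j,m)}^J\FF)\otimes\pi_P\big)^J=\dim_\FF\pi_P^{J(j,m)}.
\]
Corollaries \ref{principal} and \ref{Jbc} bound the right side by $6p^6C_0(j+m)p^{(j+m)/2}$. Since $p^j<pk$, the theorem follows.
\end{proof}

\subsection{Bounds without the logarithm}

\begin{thm}\label{main2}
If the conductor of $\chi$ divides $Np^c$, then $\mathbf m(Q;k,m,\chi)\leq C'kp^{m/2}$, where $C'$ depends only on $N,p,q_1,\dots,q_r,D$ and $c$.
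\end{thm}

\begin{proof}
Let $\mathcal N(i)$ be the set of newforms of weight $k$, nebentypus $\chi$ and level dividing $Np^i$ such that $Q(a_{q_1},\dots,a_{q_r})=0$.

Let $n\geq\max(c,2)$ be even. The group $K_n$ acts trivially on the reduction of the lattice of polynomials in $V_k$ with coefficients in $\OO$. Since $K_n$ and $K_n'$ are conjugate in $G$, Lemma \ref{reduce} and Corollary \ref{principal} give
\begin{equation}\label{eq2}
\dim_E(V_k\otimes\Pi_P)^{K_n'}=\dim_E(V_k\otimes\Pi_P)^{K_n}\leq(k-1)C_0\,p^{2n}.
\end{equation}

Let $f\in\mathcal N(2n)$, and let $\eta$ be a primitive Dirichlet character of conductor dividing $p^n$. By \cite[Proposition 3.64]{Sh}, the form with Fourier coefficients $\eta(l)a_l(f)$ lies in $S_k(Np^{2n},\chi\eta^2)\subset S_k(\Gamma_n')$. It is an eigenform away from $Np$. The quantities $a_q^2/(\chi(q)q^{k-2})$ are unchanged by twisting, so its modular symbol is killed by $P(H)$.

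The nebentypus of the twist determines $\eta^2$, which leaves at most $4$ choices for $\eta$. Given $\eta$, the eigenvalues of the twist determine $f$, by strong multiplicity one. We thus obtain at least $\frac14\varphi(p^n)\#\mathcal N(2n)$ linearly independent forms. Now \eqref{eq2} gives $\#\mathcal N(2n)\leq8C_0kp^n$.

For any $i\geq0$, take for $n$ the least even integer with $n\geq\max(c,2,i/2)$. We get $\#\mathcal N(i)\ll kp^{i/2}$. Finally, a newform whose level is exactly divisible by $p^e$ contributes at most $d(N)(m-e+1)$ dimensions to $S_k(Np^m,\chi)$. Therefore
\[
\mathbf m(Q;k,m,\chi)\leq d(N)\sum_{i=0}^m\#\mathcal N(i)\ll kp^{m/2}.\qedhere
\]
\end{proof}

\subsection{Optimality of the exponent}

The lower bound comes from the classical theta series with complex multiplication.

\begin{prop}\label{sharp}
Let $p\neq q$ be primes and let $k\geq2$. There are $N$ prime to $pq$ and $\chi$ modulo $N$ such that $\dim\ker(T_q\mid S_k(Np^m,\chi))\gg p^{m/2}$.
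\end{prop}

\begin{proof}
Choose an imaginary quadratic field $F$ of discriminant $-\Delta<-4$, prime to $pq$, in which $q$ is inert. Choose an odd prime $\ell\nmid pq$. The only unit of $F$ congruent to $1$ modulo $\ell$ is $1$. So there is a Hecke character $\theta$ modulo $\ell$ with $\theta((a))=a^{k-1}$ for $a\equiv1\bmod\ell$. Put $N=\Delta\ell^2$ and $n=\lfloor m/2\rfloor$.

Let $\rho$ be a character of the ring class group of conductor $p^n$. By \cite[Theorem 4.8.2]{Mi}, the theta series of $\theta\rho$, viewed as a character modulo $\ell p^n$, is an eigenform in $S_k(Np^{2n},\chi)$. Here $\chi$ is a character modulo $N$ which does not depend on $\rho$, because $\rho$ is trivial on ideals generated by rational integers. Since $q$ is inert, this form has $a_q=0$.

A system of eigenvalues arises from at most two characters $\theta\rho$, and the number of $\rho$ is $\gg p^n$. This proves the claim.
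\end{proof}

\section{Decomposition of modular Jacobians over finite fields}\label{jacsec}

Fix a prime $q\nmid Np$. By the Eichler--Shimura relation, the characteristic polynomial of Frobenius on $J_0(Np^m)_{\FF_q}$ is
\begin{equation}\label{ES}
\prod_f\big(X^2-a_q(f)X+q\big),
\end{equation}
where $f$ runs over a basis of $S_2(\Gamma_0(Np^m))$ consisting of eigenvectors of $T_q$.

We also use a result of Brumer \cite[Theorem 5.5]{Br}. If $p^e$ exactly divides the level of a newform of weight $2$ and trivial nebentypus, then its Hecke field contains the maximal real subfield of $\QQ(\mu_{p^s})$ for some $s\geq e/2-O(1)$. In particular, its Galois orbit has $\gg_pp^{e/2}$ elements.

\begin{thm}\label{jac}
The three assertions of Theorem \ref{thmC} hold.
\end{thm}

\begin{proof}
By Theorem \ref{main2}, there is a constant $C_1=C_1(N,p,q)$ such that, for all $m$, each complex number occurs at most $C_1p^{m/2}$ times among the $a_q(f)$ in \eqref{ES}.

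(1) Suppose that $B^h$ is an isogeny factor of $J_0(Np^m)_{\FF_q}$, and let $\alpha$ be a Frobenius eigenvalue of $B$. Then $\alpha$ is a root of \eqref{ES} of multiplicity at least $h$. Only the $f$ with $a_q(f)=\alpha+q/\alpha$ contribute to this root, each at most twice. So $h\leq2C_1p^{m/2}$.

(2) Each $a_q(f)$ is an algebraic integer all of whose conjugates lie in $[-2\sqrt q,2\sqrt q]$. If its degree is at most $g$, then the coefficients of its minimal polynomial are bounded by $(4\sqrt q)^g$ in absolute value. Hence there are at most $\exp(c_1g^2)$ such numbers, with $c_1$ depending only on $q$.

If $\alpha$ is a Frobenius eigenvalue of an abelian variety of dimension at most $c\sqrt m$, then $\alpha+q/\alpha$ has degree at most $2c\sqrt m$. By \eqref{ES}, the total dimension in question is therefore at most
\[
C_1p^{m/2}\exp(4c_1c^2m).
\]
It remains to choose $c$ with $4c_1c^2\leq\frac14\log p$.

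(3) Let $\Sigma$ be the set of numbers $\alpha+q/\alpha$, where $\alpha$ runs over the Frobenius eigenvalues of $B$. It is Galois stable and has at most $2\dim B$ elements. The isogeny classes of $\QQ$-simple factors of $J_0(Np^m)$ correspond to the Galois orbits of newforms of level dividing $Np^m$. If the reduction of such a factor shares a simple factor with $B$, then every member of the orbit has $a_q\in\Sigma$.

For each $e\leq m$, at most $2C_1p^{e/2}\dim B$ newforms of level dividing $Np^e$ have $a_q\in\Sigma$. By Brumer's theorem, those whose level is exactly divisible by $p^e$ fall into $O(\dim B)$ Galois orbits. Summing over $0\leq e\leq m$ completes the proof.
\end{proof}

\begin{rem}
Let $B$ be an elliptic curve over $\FF_q$, and let $g$ be the genus of $X_0(Np^m)$. The rank of $B$ over the function field $\FF_q(X_0(Np^m))$ equals the rank of $\Hom(J_0(Np^m)_{\FF_q},B)$. By Theorem \ref{jac}, this rank is $O(\sqrt g)$ as $m\to\infty$, whereas \eqref{logbound} gives $O(g/\log g)$.
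\end{rem}

\end{document}
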